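\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\db}{\bar\partial}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bu}{\mathbf u}
\newcommand{\tO}{\widetilde\Omega}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title[Calder\'on's problem for planar systems]{Calder\'on's problem for planar elliptic systems with critical coefficients and partial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the system $\Delta u+2A\partial_zu+2B\partial_{\bar z}u+Qu=0$ in a bounded planar domain. We prove that Cauchy data on an arbitrary open part of the boundary determine the matrices $A,B\in L^2$ and $Q\in W^{-1,r}$, $r>2$, up to gauge equivalence. In particular, such data determine potentials in $L^q$ for every $q>1$. If the domain is simply connected and the Dirichlet and Neumann data are taken on disjoint open sets, then uniqueness up to gauge holds if and only if the two sets interlace.
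\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and let $\Gamma\subset\partial\Omega$ be open and nonempty. We study the problem
\begin{equation}\label{sys}
Lu=\Delta u+2A\partial_zu+2B\partial_{\bar z}u+Qu=0\quad\text{in }\Omega,\qquad u|_{\partial\Omega\setminus\Gamma}=0,
\end{equation}
where $u$ has values in $\C^N$ and $A,B,Q$ are complex $N\times N$ matrices. We fix $r\in(2,4]$, put $r'=r/(r-1)$ and assume only that
\begin{equation}\label{class}
A,B\in L^2(\Omega),\qquad Q\in (W^{1,r'}(\Omega))^*.
\end{equation}
Thus $Q=Q^0+\operatorname{div}Q^1$, where $Q^0,Q^1\in L^r(\R^2)$ vanish outside $\Omega$. Every $Q\in L^q(\Omega)$, $q>1$, is allowed if $r$ is close to $2$. The space $L^2$ is the scale invariant one for $A$ and $B$. The normal derivative of a solution $u\in W^{1,r}(\Omega)$ is defined by
$$
\langle\partial_\nu u,\phi\rangle=\int_\Omega\big(\nabla u\cdot\nabla\phi-(2A\partial_zu+2B\partial_{\bar z}u)\cdot\phi\big)dx-\langle Qu,\phi\rangle,
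$$
and the partial Cauchy data are
$$
\mathcal C_\Gamma(L)=\{(u|_\Gamma,\partial_\nu u|_\Gamma):\ u\in W^{1,r}(\Omega)\text{ solves \eqref{sys}}\}.
$$
Two operators $L_1,L_2$ are \emph{gauge equivalent} if $L_1g=gL_2$ for a pointwise invertible matrix $g\in W^{1,r}_{\rm loc}(\Omega)$. In terms of the coefficients this reads
\begin{equation}\label{gauge}
A_2=g^{-1}A_1g+2g^{-1}\partial_{\bar z}g,\quad B_2=g^{-1}B_1g+2g^{-1}\partial_zg,\quad Q_2=g^{-1}(L_1g).
\end{equation}

The recovery of $L$ from such data is a form of Calder\'on's problem \cite{C}. Imanuvilov and Yamamoto \cite{IY15} proved uniqueness up to gauge for $A,B\in C^{5+\alpha}(\overline\Omega)$ and $Q\in C^{4+\alpha}(\overline\Omega)$ in a smooth domain, when zero is not an eigenvalue. Systems with full data were treated in \cite{AGTU}, and scalar equations with partial data in \cite{IUY10,IUY12,T}. To our knowledge, the weakest assumption on a scalar potential for arbitrary $\Gamma$ has been $Q\in W^{1,p}$, $p>2$, see \cite{IY12}. For full data, Bukhgeim's theorem \cite{Bu} was recently extended to scalar $Q\in L^q$, $q>1$, by C\^arstea and Wang \cite{CW} and by Feizmohammadi \cite{F}. First order terms in $L^2$ were reached in \cite{NRT} for the scalar conductivity equation with full data.

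Our first result is the following.

\begin{theorem}\label{T1}
Let $L_1,L_2$ satisfy \eqref{class} and let $\mathcal C_\Gamma(L_1)=\mathcal C_\Gamma(L_2)$. Then \eqref{gauge} holds in $\Omega$ with an invertible matrix $g\in W^{1,r}_{\rm loc}(\Omega\cup\Gamma)$ such that $g|_\Gamma=I$. If $Q_1,Q_2\in L^q(\Omega)$, $q>1$, then also $\partial_\nu g|_\Gamma=0$. If $A_1=A_2$, then $g=I$ and $L_1=L_2$.
\end{theorem}

No spectral assumption is made. For smooth coefficients the first two equations in \eqref{gauge} make $g$ regular up to the boundary, so the theorem of \cite{IY15} follows. The case $N=1$, $A_j=B_j=0$ extends the theorem of \cite{CW,F} to arbitrary partial data.

It is natural to ask whether the inputs and the measurements may be placed on different open sets $\Gamma_+$ and $\Gamma_-$; see the survey \cite{KS}. Theorem \ref{T1} applies if these sets meet. For disjoint sets, uniqueness of a smooth scalar potential was proved in \cite{IUY11} when each set consists of two arcs and the four arcs alternate. Counterexamples on cylinders, with the two sets on different boundary components, were found in \cite{DKN}.

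For simply connected domains we give a complete answer. We say that $\Gamma_+$ and $\Gamma_-$ \emph{interlace} if there are points $a_1,a_2\in\Gamma_+$ and $b_1,b_2\in\Gamma_-$ in the cyclic order $a_1,b_1,a_2,b_2$. If zero is not a Dirichlet eigenvalue of $L_j$, we write $u_j^f$ for the solution of $L_ju=0$ with boundary values $f$.

\begin{theorem}\label{T2}
Let $\Omega$ be simply connected with smooth boundary, and let $\Gamma_+,\Gamma_-\subset\partial\Omega$ be disjoint, nonempty and open. Consider the condition
\begin{equation}\label{disj}
\partial_\nu u_1^f=\partial_\nu u_2^f\quad\text{on }\Gamma_-\qquad\text{for all }f\in C_0^\infty(\Gamma_+).
\end{equation}
\begin{enumerate}
\item[(i)] Suppose that $\Gamma_+$ and $\Gamma_-$ interlace. Let $A_j,B_j\in L^2(\Omega)$ and $Q_j\in L^q(\Omega)$, $q\ge 2r/(r+2)$, and let zero not be a Dirichlet eigenvalue of $L_1$ or $L_2$. Then \eqref{disj} implies that $L_1$ and $L_2$ are gauge equivalent, with a matrix $g$ that tends to $I$ at every point of $\Gamma_+$.
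\item[(ii)] Suppose that $\Gamma_+$ and $\Gamma_-$ do not interlace. Then, for every $N$, there is an operator $L_2$ with arbitrarily small coefficients in $C^\infty(\overline\Omega)$ which satisfies \eqref{disj} with $L_1=\Delta$ and is not gauge equivalent to $\Delta$.
\end{enumerate}
\end{theorem}

We do not treat disjoint data on multiply connected domains, or the endpoint $Q\in L^1$.

The proofs do not use stationary phase. The global scheme for Theorem \ref{T1} consists of an exterior cap, a maximal set on which the operators match, and frames of solutions at a frontier point. It appears in \cite{OA1,OA2} for smooth coefficients in dimensions at least three. So does the continuation of a mixed Green kernel by interpolation and a singular value expansion (see also \cite{CJLT}), which we adapt in Proposition \ref{cross}. Our local argument is different. We estimate the difference of two corresponding solutions at one point, uniformly over a large family of holomorphic weights. These estimates leave the kernel of this functional with a single singularity, which is then shown to be removable. This step is modelled on P\'olya's determination of the carrier of an analytic functional from its values on exponentials. Theorem \ref{T2}(ii) uses a binary Darboux transformation \cite{MS}.

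Section 2 collects estimates for first order systems. In Section 3 we reduce Theorem \ref{T1} to a local statement, which is proved in Sections 4 and 5. Theorem \ref{T2} is proved in Section 6.

{\bf Notations.} We write $\partial=\partial_z$ and $\db=\partial_{\bar z}$. The open disc with centre $x$ and radius $\rho$ is $\DD(x,\rho)$, and $\DD_\rho=\DD(0,\rho)$. The norm of $L^t$ is $\|\cdot\|_t$. For $t>2$ let $t_*=2t/(t+2)$. Throughout,
$$
s=r_*,\qquad s'=s/(s-1),\qquad p=4r,
$$
so that $(s')_*=r'$. Transposes, denoted by $\top$, refer to the real pairing $\langle V,U\rangle=\re\int V\cdot U\,dx$. We use the theorem of Jerison and Kenig \cite[Theorem 0.5]{JK}: on a bounded planar Lipschitz domain, $\Delta:W_0^{1,r}\to W^{-1,r}$ is an isomorphism for $2\le r\le4$. The lower order part of $L$ is a norm limit of operators with smooth coefficients, hence compact. Therefore $L:W_0^{1,r}\to W^{-1,r}$ is Fredholm of index zero.

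\section{\bf Estimates for the operator $\db+M$.}

We separate real and imaginary parts. Then $u$ has values in $\R^n$, $n=2N$, and $L=\Delta+\mathsf a^1\partial_1+\mathsf a^2\partial_2+Q$ with real matrices. The $\C^n$-valued function $\partial u$ carries the whole gradient of $u$, and
$$
L=4D\partial+Q,\qquad DU=\db U+MU,\qquad MU=\tfrac12(\mathsf a^1\re U-\mathsf a^2\im U).
$$
Here $M$ is real linear with values in $\R^n$, $|M|\in L^2$, and $D^\top=-\db+M^\top$. We use two forms of the Poincar\'e lemma on a disc.

(P1) A function $U\in L^r$ equals $\partial u$ for a real $u\in W^{1,r}$ if and only if $\im DU=\im\db U=0$.

(P2) Let $v\in W^{1,r'}$ be real, let $\mu\in L^{r'}$, and let $\langle v,D\partial\psi\rangle=\langle\mu,\partial\psi\rangle$ for all real test functions $\psi$. Then $D^\top(v+i\tilde v)=\mu$ for a real $\tilde v\in W^{1,r'}\subset L^{s'}$, which is locally constant on any open set where $v$ and $\mu$ vanish. Indeed, $\re\partial(D^\top v-\mu)=0$, so $D^\top v-\mu=i\db\tilde v$, and $M^\top(i\tilde v)=0$.

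\begin{proposition}\label{car}
Let $O\subset\C$ be bounded and open, $m\in L^2(O)$ and $2<t<\infty$. Let a vector function $V\in L^t_{\rm loc}(O)$ satisfy
\begin{equation}\label{ineq}
|\db V|\le m|V|+|f|,\qquad f\in L^{t_*}(O).
\end{equation}
\begin{enumerate}
\item[(a)] If $V$ has compact support in $O$, then $\|V\|_t\le C\|f\|_{t_*}$.
\item[(b)] If $f=0$ and $O'\Subset O$, then $\|V\|_{L^p(O')}\le C\|V\|_{L^2(O)}$.
\item[(c)] If $f=0$, $O$ is connected and $V$ vanishes on a disc, then $V=0$.
\end{enumerate}
The constants depend only on $O,O',m$ and the exponents.
\end{proposition}

Multiplication of $V$ and $f$ by a holomorphic function preserves \eqref{ineq} with the same $m$. Hence (a) and (b) hold with any holomorphic weight, and \emph{the constants do not depend on the weight}.

\begin{proof}
The Cauchy transform $\db^{-1}$ maps $L^{t_*}(\C)$ to $L^t(\C)$, and $\|mV\|_{t_*}\le\|m\|_2\|V\|_t$. This proves (a) when $m$ has small $L^2$ norm on $\supp V$. Choose $\rho$ so that $m$, extended by zero, is that small on every disc of radius $4\rho$. Let $\chi$ be supported in $\{\rho/4<|z-x|<4\rho\}$ and equal to one on $\{\rho/2\le|z-x|\le3\rho\}$. The small case, applied to $(z-x)^{-k}\chi V$, gives for all $k\in\mathbb N$
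$$
\|V\|_{L^t(\DD(x,2\rho))}\le C8^k\big(\|V\|_{L^t(\DD(x,\rho))}+\|f\|_{t_*}\big)+C(2/3)^k\|V\|_{L^t(\DD(x,4\rho))}.
$$
Letting $k\to\infty$ we obtain (c). For (a), extend $V$ by zero and iterate this inequality along finitely many chains of discs that start outside $O$. We get $\|V\|_t\le C_\varepsilon\|f\|_{t_*}+\varepsilon\|V\|_t$ for every $\varepsilon>0$.

For (b), write $\db V=M_0V$ with $|M_0|\le m$. Let $\chi$ be a cutoff in a small disc, and set $M_0=0$ outside that disc. Then $(1-\db^{-1}M_0)(\chi V)=\db^{-1}(V\db\chi)$. The same Neumann series inverts $1-\db^{-1}M_0$ on $L^t(\C)$ and on $L^p(\C)$. Hence $\|\chi V\|_p\le C\|V\db\chi\|_{p_*}\le C\|V\|_2$.
\end{proof}

A \emph{frame} is a pointwise invertible matrix $\bu\in W^{1,r}$ with $L\bu=0$. For any frame, $\bu^{-1}L\bu$ has no zero order term. It therefore has the form $4D\partial$, with a new $M\in L^2$.

\begin{proposition}\label{ucp}
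Frames exist near every point. On a connected open set, a solution $u\in W^{1,r}_{\rm loc}$ of $Lu=0$, or $v\in W^{1,r'}_{\rm loc}$ of $L^\top v=0$, which vanishes on a disc vanishes identically.
\end{proposition}

\begin{proof}
Locally $Q=\operatorname{div}Q'$ with $Q'\in L^r$, and $Qy=\operatorname{div}(Q'y)-Q'\cdot\nabla y$. On a disc of radius $\rho$ give $W_0^{1,r}$ the norm $\|\nabla y\|_r$, and give $W^{-1,r}$ the norm dual to $\|\nabla\phi\|_{r'}$. Then $\Delta^{-1}$ is bounded independently of $\rho$, and $\|y\|_\infty\le C\rho^{1-2/r}\|\nabla y\|_r$. The lower order part of $L$ has norm at most $C(\|M\|_2+\rho^{1-2/r})$, the first norm being taken over the disc. So for small $\rho$ the equation $Ly=-Q$ has a matrix solution with $\|y\|_\infty\le C\rho^{1-2/r}$, and $I+y$ is a frame.

We may now assume locally that $L=4D\partial$. The second claim follows from Proposition \ref{car}(c), applied to $\partial u$ or to the function $v+i\tilde v$ of (P2).
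\end{proof}

\begin{proposition}\label{gain}
Let $\Phi$ be holomorphic near the closure of $\DD=\DD(x_0,R)$ and let $w\in W^{1,p}(\DD)$. Then, with $C=C(p,R)$,
$$
|(e^{-\Phi}w)(x_0)|\le C(1+|\Phi'(x_0)|)^{-1+2/p}\big(\|e^{-\Phi}w\|_{L^\infty(\DD)}+\|e^{-\Phi}\nabla w\|_{L^p(\DD)}\big).
$$
\end{proposition}

\begin{proof}
We may assume that the last factor is one and that $\tau=|\Phi'(x_0)|\ge1$. Put $y=e^{-\Phi}w$. Since $\db y=e^{-\Phi}\db w$, the Calder\'on--Zygmund estimate bounds $\nabla y$ in $L^p(\DD(x_0,R/2))$. Then $\Phi'y=e^{-\Phi}\partial w-\partial y$ is bounded in the same space. On $\DD(x_0,R/2\tau)$, Morrey's inequality gives $|y-y(x_0)|\le C\tau^{-1+2/p}$. The mean value $\bar\tau$ of $|\Phi'|$ over this disc is at least $\tau$. Averaging $|\Phi'||y(x_0)|\le|\Phi'y|+|\Phi'||y-y(x_0)|$, we get $\bar\tau|y(x_0)|\le C\tau^{2/p}+C\bar\tau\tau^{-1+2/p}$.
\end{proof}

\begin{proposition}\label{ident}
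Let $D_j=\db+M_j$, $j=1,2$, be given on a disc $\DD$. Suppose that for every closed disc $R\subset\DD$ and every $c\in\R^n$ the equation
\begin{equation}\label{mu}
D_2^\top V=\mu:=1_R(M_1-M_2)^\top c
\end{equation}
has a solution $V\in L^{s'}$ supported in $R$. Then $M_1=M_2$ in $\DD$.
\end{proposition}

\begin{proof}
We have $\int\mu=\int M_2^\top V$, and $\|V\|_{s'}\le C\|\mu\|_{r'}$ by Proposition \ref{car}(a). H\"older's inequality gives $|\int\mu|\le C|R|^{1/2}\|M_2\|_{L^2(R)}\|\mu\|_{L^2(R)}$. As $R$ shrinks to a Lebesgue point of $|M_1|^2+|M_2|^2$, this is $O(|R|^{3/2})$. By Lebesgue differentiation, $(M_1-M_2)^\top c=0$ almost everywhere.
\end{proof}

\section{\bf Step 1: Reduction to a local problem.}

Assume the hypotheses of Theorem \ref{T1}. Near a point of $\Gamma$, the domain lies above a Lipschitz graph. Lower this graph by a small smooth bump that is positive on an interval. We obtain a Lipschitz domain $\tO\supset\Omega$ with $\tO\cap\partial\Omega\subset\Gamma$ and with a connected cap $E=\tO\setminus\overline\Omega$. Extend the coefficients by zero.

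\begin{proposition}\label{green}
After adding the same potential from $C_0^\infty(E)$ to both operators, $L_j:W_0^{1,r}(\tO)\to W^{-1,r}(\tO)$ has an inverse $G_j$ for $j=1,2$. For $f\in C_0^\infty(E)$ we have $G_1f=G_2f$ outside $\Omega$. For each $j$ and each $x\in\tO$, the vectors $G_jf(x)$, $f\in C_0^\infty(E)$, span $\R^n$.
\end{proposition}

\begin{proof}
Choose a matrix $P\in C_0^\infty(E)$ that minimizes $\dim\ker(L_2+P)$. Suppose that this dimension is positive, and take nonzero $u\in\ker(L_2+P)$ and $v\in\ker(L_2+P)^\top$. By Proposition \ref{ucp} there is $P'\in C_0^\infty(E)$ with $\langle v,P'u\rangle\ne0$. For small $\varepsilon\neq0$, the Fredholm operator $L_2+P+\varepsilon P'$ then has a smaller kernel, a contradiction. We include $P$ in $L_1$ and $L_2$.

Let $u_2\in W^{1,r}_0(\tO)$ solve $L_2u_2=0$ in $\Omega$. Replace $u_2$ in $\Omega$ by a solution for $L_1$ with the same partial Cauchy data. The resulting function $u_1\in W_0^{1,r}(\tO)$ satisfies $L_1u_1=L_2u_2$ in $\tO$, by the definition of $\partial_\nu$. The same holds with the indices exchanged. Hence an element of $\ker L_1$ vanishes in $E$, and so vanishes everywhere. Thus $L_1$ is invertible, and $G_1f=G_2f$ outside $\Omega$.

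Finally, if $c\cdot G_jf(x)=0$ for all $f$, then $G_j^\top(c\delta_x)\in W_0^{1,r'}$ vanishes in $E$. By Proposition \ref{ucp} it vanishes in $\tO\setminus\{x\}$, so $c=0$.
\end{proof}

Call a connected open set $O$, $E\subset O\subset\tO$, \emph{matched} if there is an invertible $g\in W^{1,r}_{\rm loc}(O)$ with $L_1g=gL_2$ in $O$ and $g=I$ in $E$. In that case
\begin{equation}\label{match}
G_1(gf)=gG_2f\quad\text{in }O\qquad\text{for }f\in W^{-1,r},\ \supp f\Subset O.
\end{equation}
For $f\in C_0^\infty(E)$ this follows from Propositions \ref{green} and \ref{ucp}. In general, take $\psi\in C_0^\infty(O)$ and put $v=g^\top G_1^\top\psi-G_2^\top(g^\top\psi)$. Then $L_2^\top v=0$ in $O$, and $v=0$ in $E$ by the first case. So $v=0$ in $O$, which is \eqref{match}.

By \eqref{match} and the spanning property, $g(x)$ does not depend on $O$. Since $E$ is matched, there is a largest matched set $O$. We shall prove that $O=\tO$.

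Suppose not. Then some disc in $O$ touches $\partial O$ at a point of $\tO$, which we take as the origin. Choose $f_1,\dots,f_n\in C_0^\infty(E)$ such that both matrices $\bu_j=(G_jf_1,\dots,G_jf_n)$ are invertible at $0$. This is possible because the two determinants are nonzero polynomials in $(f_1,\dots,f_n)$. After a rotation and a dilation, $\bu_1$ and $\bu_2$ are frames near $\overline\DD_3$, and
$$
\Sigma\cap\DD_3\subset O,\qquad\text{where }\Sigma=\{z:|\arg(-z)|<\pi/4\}.
$$
Write $\bu_j^{-1}L_j\bu_j=4D_j\partial$, with $D_j=\db+M_j$. On $O\cap\DD_3$ we have $g=\bu_1\bu_2^{-1}$ and $M_1=M_2$. If we prove that
\begin{equation}\label{goal}
M_1=M_2\quad\text{near }0,
\end{equation}
then $\bu_1\bu_2^{-1}$ extends $g$ to a larger matched set, which is a contradiction.

\begin{proposition}\label{K}
There are bounded real linear operators $K_j:L^s(\DD_1;\C^n)\to L^r(\DD_1;\C^n)$ with the following properties.
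\begin{enumerate}
\item[(a)] $D_jK_jf=f$ in $\DD_1$.
\item[(b)] $K_2D_2U=U$ if $U\in L^r$ has compact support in $\DD_1$ and $D_2U\in L^s$. In particular $D_2^\top K_2^\top\mu=\mu$ for $\mu\in L^{r'}(\DD_1)$.
\item[(c)] If $f=0$ outside $\Sigma$, then $K_1f-K_2f=\partial w_f$, where $w_f\in W^{1,r}(\DD_1)$ is real and vanishes in $\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\vartheta\in C_0^\infty((\Sigma\cap\DD_2)\setminus\overline\DD_1)$ with $\int\vartheta=1$. For $k\in L^s(\DD_1)$, Bogovski\u\i's formula \cite{Bo}
$$
X(x)=\int k(y)(x-y)\int_1^\infty\vartheta(y+\theta(x-y))\,\theta\,d\theta\,dy
$$
solves $\operatorname{div}X=k-\vartheta\int k$. The field $X$ is supported in the convex hull of $\supp k\cup\supp\vartheta$, and $|X|\le C|k|*|x|^{-1}$. Since $2\im\db\alpha=\partial_1\im\alpha+\partial_2\re\alpha$, we obtain a bounded map $f\mapsto\alpha\in L^r$ with
$$
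\im\db\alpha=\im f-\vartheta\int\im f,\qquad\supp\alpha\Subset\DD_2.
$$
Put $\widetilde G_j=\bu_j^{-1}G_j\bu_j$ and
$$
K_jf=\alpha+4\partial\widetilde G_j\re(f-D_j\alpha).
$$
Then (a) is immediate. If $f=D_2U$, then $\int\im f=0$. By (P1), $U-\alpha=\partial\psi$ with a real $\psi$ compactly supported in $\DD_2$. Hence $f-D_2\alpha=D_2\partial\psi$ and $K_2f=\alpha+\partial\psi=U$.

If $\supp f\Subset\Sigma$, then $\supp\alpha\Subset\Sigma$ by convexity, and $D_1\alpha=D_2\alpha$. By \eqref{match}, the function $w_f=4(\widetilde G_1-\widetilde G_2)\re(f-D_2\alpha)$ vanishes in $\Sigma\cap\DD_1$. The general case of (c) follows by density.
\end{proof}

\section{\bf Step 2: Weighted estimates.}

Fix $\delta>0$ with $(2\delta)^{-1/2}\cos(7\pi/16)\ge9$. For $0<\rho\le\delta$ put
$$
\mathcal A_\rho=\{\delta\rho<|z|<\rho/\delta\},\qquad S_\rho=\{\rho/2<|z|<2\rho\}.
$$

\begin{proposition}\label{two}
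Let $m\in L^2$, $t>2$, and let $V\in L^t(\mathcal A_\rho)$ satisfy $|\db V|\le m|V|$. Then
$$
\|V\|_{L^2(S_\rho)}\le C\|V\|_{L^2(\mathcal A_\rho\cap\Sigma)}^{2/3}\|V\|_{L^2(\mathcal A_\rho)}^{1/3}.
$$
\end{proposition}

\begin{proof}
Let $H=(z/\rho)^{1/2}+(z/\rho)^{-1/2}$ in the sector $|\arg z|<7\pi/8$. There $\re H\ge0$. Moreover $\re H\le3$ on $S_\rho$, and $\re H\ge9$ if $|z|\le2\delta\rho$ or $|z|\ge\rho/2\delta$. Take a cutoff $\chi$ supported in the intersection of this sector with $\mathcal A_\rho$, and equal to one on $\{2\delta\rho\le|z|\le\rho/2\delta\}\setminus\Sigma$. Proposition \ref{car}(a), applied to $e^{-\tau H}\chi V$, gives
$$
\|V\|_{L^2(S_\rho)}\le Ce^{3\tau}\|V\|_{L^2(\mathcal A_\rho\cap\Sigma)}+Ce^{-6\tau}\|V\|_{L^2(\mathcal A_\rho)}\qquad\text{for all }\tau\ge0.
$$
It remains to optimize in $\tau$.
\end{proof}

Let $\rho_1=\delta^5$, $\rho_2=\delta^3$, $\rho_3=\delta$ and $W=\{\rho_1<|z|<\rho_3\}$. The annuli $\mathcal A_{\rho_1},\mathcal A_{\rho_2},\mathcal A_{\rho_3}$ are disjoint and lie in $\DD_1$.

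\begin{proposition}\label{cross}
If $f\in L^2(\DD_1)$ vanishes outside $\Sigma\setminus W$, then
$$
\|K_1f\|_{L^2(S_{\rho_2})}\le C\|K_2f\|_{L^2(W)}.
$$
\end{proposition}

\begin{proof}
Let $Y=(\Sigma\cap\DD_1)\setminus\mathcal A_{\rho_2}$ and regard $L^2(Y)$ as a real Hilbert space. Define $T:L^2(Y)\to L^2(\Sigma\cap\mathcal A_{\rho_2})$ by restricting $K_2e$, which equals $K_1e$ in $\Sigma$. By Proposition \ref{two},
\begin{equation}\label{first}
\|K_1e\|_{L^2(S_{\rho_2})}\le C\|Te\|^{2/3}\|e\|^{1/3}.
\end{equation}
Let $P_k$, $k\ge0$, be the spectral projection of $(T^*T)^{1/2}$ for the interval $(2^{-k-1}\|T\|,2^{-k}\|T\|]$. A unit vector $e$ in the range of $P_k$ has the form $T^*\psi$ with $\|\psi\|\le C2^k$. The function $V=K_2^\top\bar\psi$ equals $\bar e$ on $Y$, has norm at most $C2^k$ in $L^{s'}(\DD_1)$, and solves $D_2^\top V=0$ in $\mathcal A_{\rho_1}\cup\mathcal A_{\rho_3}$. By Proposition \ref{two},
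$$
\|V\|_{L^2(S_{\rho_1}\cup S_{\rho_3})}\le C2^{k/3}.
$$
Let $\chi\in C_0^\infty(W)$ equal one for $2\rho_1\le|z|\le\rho_3/2$, and let $U=K_2f$. Proposition \ref{K}(b) gives $\chi U=K_2(U\db\chi)$. Therefore
$$
|(f,e)|=|\langle\bar\psi,\chi U\rangle|=|\langle V,U\db\chi\rangle|\le C2^{k/3}\|U\|_{L^2(W)}.
$$
Thus $\|P_kf\|\le C2^{k/3}\|U\|_{L^2(W)}$, and \eqref{first} yields $\|K_1P_kf\|_{L^2(S_{\rho_2})}\le C2^{-k/3}\|U\|_{L^2(W)}$. We sum over $k$. By \eqref{first}, the component of $f$ in $\ker T$ contributes nothing.
\end{proof}

Fix $\sigma\in(0,\rho_1/4)$ so small that
\begin{equation}\label{sigma}
\beta:=\frac{5\sigma}{4(\rho_1-\sigma)}<1,\qquad\epsilon:=\frac{2\log5}{\log(1/\beta)}<\frac1r.
\end{equation}
Put $z_*=-\sigma$, so that $\DD(z_*,\sigma/2)\subset\Sigma$, and
$$
X=\DD_{\rho_3}\setminus\overline{\DD(z_*,\sigma/4)}\supset W,\qquad Y_0=(\Sigma\cap\DD_1)\setminus\overline X.
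$$
Fix $x_0\in\DD_{\sigma/4}$. A \emph{phase} is a holomorphic function $\Phi$ on $\C\setminus\{z_*\}$ with $\Phi(x_0)=0$. We write
$$
\varphi=\re\Phi,\qquad\kappa(\Phi)=\sup_W\varphi-\inf_W\varphi.
$$
Note that $\kappa$ is a seminorm on the real vector space of phases.

\begin{proposition}\label{weighted}
There is $C$ such that for all phases $\Phi$ and all $f\in L^2(Y_0)$,
$$
|w_f(x_0)|\le Ce^{\kappa(\Phi)}(1+|\Phi'(x_0)|)^{-1+2/p}\|e^{-\varphi}K_2f\|_{L^r(X)}.
$$
\end{proposition}

\begin{proof}
Put $U_j=K_jf$, $w=w_f$ and $\mathcal N=e^{\kappa(\Phi)}\|e^{-\varphi}U_2\|_{L^r(X)}$. Then $D_jU_j=0$ in $X$. Proposition \ref{cross} and the Poincar\'e--Sobolev inequality, which applies because $w=0$ in $\Sigma$, give
$$
\|e^{-\varphi}U_1\|_{L^2(S_{\rho_2})}+\|e^{-\varphi}w\|_{L^r(S_{\rho_2})}\le C\mathcal N.
$$
Take $\chi\in C_0^\infty(X\cap\DD_{2\rho_2})$ equal to one on $\DD_{\rho_2}\setminus\DD(z_*,\sigma/2)$. In $\DD(z_*,\sigma/2)$ we have $U_1=U_2$ and $w=0$. So Proposition \ref{car}(a) gives $\|e^{-\Phi}\chi U_1\|_r\le C\mathcal N$. Since $\db w=\overline{U_1-U_2}$, it follows that $\|\db(e^{-\Phi}\chi w)\|_r\le C\mathcal N$. By the Cauchy formula, $\|e^{-\Phi}\chi w\|_\infty\le C\mathcal N$.

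Now $\chi=1$ on $\DD_{\sigma/2}$, and Proposition \ref{car}(b) bounds $e^{-\Phi}U_1$ and $e^{-\Phi}U_2$ in $L^p(\DD_{3\sigma/8})$ by $C\mathcal N$. We conclude by Proposition \ref{gain} on $\DD(x_0,\sigma/8)$.
\end{proof}

\section{\bf Step 3: End of the proof of Theorem \ref{T1}.}

\begin{proposition}\label{zero}
For every $f\in L^2(Y_0)$ we have $w_f(x_0)=0$.
\end{proposition}

\begin{proof}
Let $\lambda(f)$ be one component of $w_f(x_0)$. By Proposition \ref{weighted} and the Hahn--Banach theorem, for each phase there is $\mu_\Phi\in L^{r'}(X)$, which we extend by zero, such that
\begin{equation}\label{HB}
\lambda(f)=\langle\mu_\Phi,K_2f\rangle\ \ \text{for }f\in L^2(Y_0),\qquad
\|e^\varphi\mu_\Phi\|_{r'}\le Ce^{\kappa(\Phi)}(1+|\Phi'(x_0)|)^{-1+2/p}.
\end{equation}
Put $V_\Phi=K_2^\top(\mu_0-\mu_\Phi)$. This function solves $D_2^\top V_\Phi=\mu_0-\mu_\Phi$ and vanishes in $Y_0$. Both components of $\DD_1\setminus\overline X$ meet $Y_0$. By Proposition \ref{car}(c), $V_\Phi$ is supported in $\overline X$.

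If $\Psi$ is a phase with $|\re\Psi-\varphi|\le1$ on $X$, then Proposition \ref{car}(a) gives
\begin{equation}\label{step}
\|e^\varphi(V_\Psi-V_\Phi)\|_{s'}\le Ce^{\kappa(\Phi)}\big(1+\min(|\Phi'(x_0)|,|\Psi'(x_0)|)\big)^{-1+2/p}.
\end{equation}

\emph{Construction of a limit.} Let $O_\Phi=\{y\in\DD_1\setminus\{z_*\}:\varphi(y)>\kappa(\Phi)\}$ and $\Lambda=\sup_X|\varphi|$. Suppose that $\varphi-\kappa(\Phi)\ge c>0$ on a set $Z$. Apply \eqref{step} to consecutive multiples $\tau\Phi$, with $\tau$ increasing in steps of at most $1/\Lambda$. The differences are $O(e^{-c\tau})$ in $L^{s'}(Z)$. Hence $V_{\tau\Phi}$ converges in $L^{s'}(Z)$ to a limit $V$ as $\tau\to\infty$. If $|\Phi'(x_0)|\ge1$, summing the differences from $V_0=0$ gives
\begin{equation}\label{growth}
\|V\|_{L^{s'}(Z)}\le C+C\Lambda\int_0^\infty e^{-c\tau}\tau^{-1+2/p}d\tau\le C(1+\Lambda c^{-2/p}),
\end{equation}
with $C$ independent of $\Phi$ and $Z$. By \eqref{HB}, $\mu_{\tau\Phi}\to0$ in $L^{r'}(Z)$. So $D_2^\top V=\mu_0$ in $O_\Phi$.

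The limit does not depend on the phase. Indeed, let $Z\Subset O_\Phi\cap O_\Psi$. Since $\kappa$ is convex, there is $c>0$ such that every phase $\Theta$ on the segment from $\tau\Phi$ to $\tau\Psi$ satisfies $\re\Theta-\kappa(\Theta)\ge c\tau$ on $Z$. This segment splits into $O(\tau)$ steps to which \eqref{step} applies. Thus $\|V_{\tau\Phi}-V_{\tau\Psi}\|_{L^{s'}(Z)}=O(\tau e^{-c\tau})$.

\emph{Choice of phases.} Let $\omega(z)=(x_0-z_*)/(z-z_*)$. Then $|\omega|\le\beta$ on $W$ and $|\omega|\le5$ on $X$. The phases
$$
\Phi=\zeta(\omega^k-1),\qquad|\zeta|=1,\quad k\ge1,
$$
satisfy $\kappa(\Phi)\le2\beta^k$, $\Lambda\le5^k+1$ and $|\Phi'(x_0)|\ge1$. If $y\ne x_0,z_*$, then $\omega(y)\ne1$, so $\omega(y)^k$ does not tend to $1$. Hence $y\in O_\Phi$ for suitable $k$ and $\zeta$. We have thus defined a solution of $D_2^\top V=\mu_0$ in $\DD_1\setminus\{x_0\}$ which vanishes outside $\overline X$.

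Let $Z_\rho=\{\rho\le|y-x_0|\le2\rho\}$ with $\rho$ small, and let $k$ be the least integer with $\beta^k\le\rho^2$. Then $5^k\le5\rho^{-\epsilon}$ by \eqref{sigma}. Since $k\rho\to0$ as $\rho\to0$, we also have $|\omega^k-1|\ge\rho$ on $Z_\rho$. So $Z_\rho$ is covered by the four sets $\{\varphi-\kappa(\Phi)\ge\rho/2\}$ with $\zeta=\pm1,\pm i$. By \eqref{growth},
$$
\|V\|_{L^{s'}(Z_\rho)}\le C\rho^{-\epsilon-2/p}.
$$

\emph{Removal of the singularity.} Let $U=K_2f$. Then $U\in W^{1,s}_{\rm loc}(\DD_1)$, and $D_2U=f$ vanishes almost everywhere on $\overline X$. Near $x_0$ we have $U\in L^p$ by Proposition \ref{car}(b). Take a cutoff $\eta_\rho$ equal to $0$ on $\DD(x_0,\rho)$ and to $1$ outside $\DD(x_0,2\rho)$, with $|\nabla\eta_\rho|\le C/\rho$. Then $\|U\db\eta_\rho\|_s\le C\rho^{2/r-2/p}$. Since $p=4r$,
$$
|\langle\mu_0,\eta_\rho U\rangle|=|\langle V,U\db\eta_\rho\rangle|\le C\rho^{2/r-4/p-\epsilon}=C\rho^{1/r-\epsilon}.
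$$
As $\rho\to0$, the left side tends to $|\lambda(f)|$ and the right side tends to zero.
\end{proof}

Since $x_0\in\DD_{\sigma/4}$ was arbitrary, $K_1f=K_2f$ in $\DD_{\sigma/4}$. Hence $(M_1-M_2)K_2f=0$ there for all $f\in L^2(Y_0)$. Let $R\subset\DD_{\sigma/4}$ and $\mu$ be as in \eqref{mu}. Then $K_2^\top\mu$ vanishes in $Y_0$, and by Proposition \ref{car}(c) it is supported in $R$. Proposition \ref{ident} now gives \eqref{goal}. Therefore $L_1g=gL_2$ in all of $\tO$, with $g=I$ in $E$.

It remains to check the other properties of $g$. It solves
\begin{equation}\label{ode}
2\partial_kg=g\,\mathsf a_2^k-\mathsf a_1^kg,\qquad k=1,2.
\end{equation}
By Proposition \ref{car}(c), a solution of \eqref{ode} is determined by its values in $E$. The commutator of $g$ with multiplication by $i$ solves \eqref{ode} and vanishes in $E$. So $g$ is complex linear, and \eqref{gauge} holds.

Given any other point of $\Gamma$, attach a second cap there, shrinking $E$ if necessary, and repeat the proof with sources in $E$. The resulting gauge agrees with $g$ in $\Omega$ by uniqueness for \eqref{ode}. It equals $I$ in the second cap, because $G_1f=G_2f$ there. So $g\in W^{1,r}_{\rm loc}(\Omega\cup\Gamma)$ and $g|_\Gamma=I$.

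If $Q_j\in L^q$, the equation $L_1g=gQ_2$ shows that $g\in W^{2,\min(q,s)}_{\rm loc}$ across the base of each cap. Thus $\nabla g$ has zero trace on $\Gamma$. If $A_1=A_2$, then $2\db(g-I)=(g-I)A_1-A_1(g-I)$, and $g=I$ by Proposition \ref{car}(c). Theorem \ref{T1} is proved. \hfill$\blacksquare$

\begin{remark}
The only global facts used were the Fredholm property and connectedness. All other arguments take place in one conformal chart. Hence Theorem \ref{T1} also holds for operators $\Delta_{\mathfrak g}+{}$(lower order terms) on a given compact connected Riemannian surface with smooth boundary. In isothermal coordinates one only has to absorb the conformal factor into $\widetilde G_j$.
\end{remark}

\section{\bf Data on disjoint sets. Proof of Theorem \ref{T2}.}

\subsection*{Interlacing sets}
Assume the hypotheses of Theorem \ref{T2}(i), so that $Q_j\in L^s$. By a conformal map we may take $\Omega$ to be the unit disc. Now $G_j$ denotes the Dirichlet inverse of $L_j$ in $\Omega$. The operators $L_j$ are also injective on $W_0^{1,r_0}(\Omega)$ for $2<r_0<r$. Indeed, they have index zero there, and their range contains the dense subspace $W^{-1,r}(\Omega)$.

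Let $\gamma_\pm\subset\Gamma_\pm$ be open arcs with disjoint closures. Let $\zeta$ map $\Omega$ conformally onto a rectangle $(0,\ell)\times(0,\pi)$, taking $\gamma_-$ to the left side and $\gamma_+$ to the right side. Put $h=\re\zeta$.

\begin{proposition}\label{half}
Let $\phi\in L^s(\Omega)$ vanish on $\{h<c\}$, where $0<c<\ell$. There is a unique solution $\mathcal K\phi$ of $L_1u=0$ in $\{h<c\}$ with the same Cauchy data on $\gamma_-$ as $G_2\phi$. For $x\in\Omega$ with $h(x)<c$,
$$
|\mathcal K\phi(x)|\le C(c-h(x))^{-2/p}\|\phi\|_s,
$$
where $C$ does not depend on $c$ or $\phi$.
\end{proposition}

\begin{proof}
Uniqueness follows from Proposition \ref{ucp}, after extending the difference of two solutions by zero across $\gamma_-$.

We use the coordinate $\xi=e^\zeta$ on $\Omega'=\{1<|\xi|<e^\ell,\ \im\xi>0\}$. The map $\xi\mapsto z$ is smooth on $\overline{\Omega'}$, and its derivative vanishes only at the corners, to first order. Hence the transformed coefficients are again in $L^2$ and $L^s$, and
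$$
W^{1,r}(\Omega)\subset W^{1,r}(\Omega')\subset W^{1,r_0}(\Omega)\quad\text{for some }r_0>2.
$$
So both Dirichlet problems are uniquely solvable in $W^{1,r}(\Omega')$. For integers $k\ge2$ put
$$
\|u\|_{(k)}=\big\||\xi|^{-k}u\big\|_\infty+\big\||\xi|^{-k}\nabla u\big\|_r.
$$
On a fixed disc centred at $0$, functions with $y(0)=0$ satisfy
\begin{equation}\label{hardy}
\big\||\xi|^{-k}y\big\|_\infty\le Ck^{-1+2/r}\big\||\xi|^{-k}\nabla y\big\|_r.
\end{equation}
To see this, put $\xi_j=(1-1/k)^j\xi$, apply Morrey's inequality on the discs with diameters $[\xi_{j+1},\xi_j]$, and sum, using $|\xi_j|^k\le e^{-j}|\xi|^k$.

\emph{An estimate for corresponding solutions.} Let $\mathcal S$ be the space of solutions $u\in W^{1,r}(\Omega')$ of $L_2u=0$ that vanish on the boundary outside $\gamma_+$. Let $\mathcal Tu$ be the solution for $L_1$ with the same boundary values. The traces of elements of $\mathcal S$ are limits of functions in $C_0^\infty(\gamma_+)$. So by \eqref{disj}, $w=\mathcal Tu-u$ has zero Cauchy data on $\gamma_-$. Also $w=0$ on $\partial\Omega'$ and $L_1w=(L_2-L_1)u$.

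Extend $w$ by odd reflection in the real axis and in the circle $|\xi|=e^\ell$, and then by zero outside $1<|\xi|<e^{2\ell}$. The Laplacian acquires no singular part. Here we use that no nonzero distribution supported at the corners lies in $W^{-1,r}$. At each reflected point the weight $|\xi|^{-k}$ is at most its value at the original point. Apply Proposition \ref{car}(a) to $\xi^{-k}\partial w$, and absorb the term $Q_1w$ by \eqref{hardy}. For all $k\ge k_0$ we obtain
$$
\|w\|_{(k)}\le C\big\||\xi|^{-k}(L_2-L_1)u\big\|_s\le C\|u\|_{(k)}.
$$
Hence
\begin{equation}\label{Tk}
\|\mathcal Tu\|_{(k)}\le C\|u\|_{(k)},\qquad
|\mathcal Tu(x)|\le Ck^{-1+2/p}e^{kh(x)}\|u\|_{(k)}.
\end{equation}
For the second bound, write $\mathcal Tu=\bu\tilde u$ with a frame $\bu$ near $x$. Then apply Proposition \ref{car}(b) to $e^{-k\zeta}\partial\tilde u$ and Proposition \ref{gain} to $\tilde u$, with $\Phi=k\zeta$.

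\emph{Weighted solutions.} Extend the coefficients of $L_2=4D\partial+Q_2$ to the annulus $e^{-\ell}<|\xi|<e^\ell$ so that the reflections $\xi\mapsto\bar\xi$ and $\xi\mapsto1/\bar\xi$ preserve the equation. Extend them by zero to the disc $|\xi|<e^\ell$, and extend $\phi$ by zero. For test functions $V$ on this disc, Proposition \ref{car}(a) gives
$$
\|\xi^kV\|_{s'}\le C\|\xi^kD^\top V\|_{r'}.
$$
By duality, $4DU=\phi$ has a solution with $\|\xi^{-k}U\|_r\le C\|\xi^{-k}\phi\|_s$. By (P1), $U=\partial y$ with a real $y$ such that $y(0)=0$. By \eqref{hardy}, for large $k$ the term $Q_2y$ can be included by iteration. We obtain a solution $y$ of $L_2y=\phi$ with $\|y\|_{(k)}\le C\|\xi^{-k}\phi\|_s$. On $\Omega'$ put
$$
y_k(\xi)=y(\xi)-y(\bar\xi)-y(1/\bar\xi)+y(1/\xi).
$$
Increasing $k_0$ if necessary, we have for $k\ge k_0$
$$
L_2y_k=\phi,\qquad y_k=0\ \text{ on }\partial\Omega'\setminus\gamma_+,\qquad\|y_k\|_{(k)}\le Ce^{-kc}\|\phi\|_s.
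$$

\emph{Summation.} The functions $G_2\phi-y_{k_0}$ and $y_k-y_{k+1}$ belong to $\mathcal S$. Define
$$
\mathcal K\phi=\mathcal T(G_2\phi-y_{k_0})+\sum_{k\ge k_0}\mathcal T(y_k-y_{k+1}).
$$
For each $c'<c$, the series converges in $W^{1,r}(\{h<c'\})$ by \eqref{Tk}, and $y_k\to0$ in this space. The partial sums have the same Cauchy data on $\gamma_-$ as $G_2\phi-y_k$. So the sum is the required solution. The estimate follows from \eqref{Tk} and from $\sum_kk^{-1+2/p}e^{-k\rho}\le C\rho^{-2/p}$.
\end{proof}

\begin{proposition}\label{point}
Let $f\in C_0^\infty(\Gamma_+)$ and $x_0\in\Omega$. If $u_2^f(x_0)=0$, then $u_1^f(x_0)=0$.
\end{proposition}

\begin{proof}
By a M\"obius map we may assume that $x_0=0$. Let $a_1,b_1,a_2,b_2$ be interlacing points. For $a\in\supp f\cup\{a_1,a_2\}$ and $b\in\{b_1,b_2\}$ consider the convex sectors
$$
S_{ab}=\{z\in\overline\Omega:\ \re(z\,\overline{(a-b)})>\varepsilon|z|\}.
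$$
The chords $[a_1,a_2]$ and $[b_1,b_2]$ cross. Hence no nonzero real linear functional $l$ satisfies $\max_il(a_i)\le\min_jl(b_j)$. So for small $\varepsilon$ the four sectors $S_{a_ib_j}$ cover $\overline\Omega\setminus\{0\}$. We may also assume that $a,-b\in S_{ab}$ for all pairs.

For each pair choose short arcs $\gamma_+\ni a$ and $\gamma_-\ni b$ such that the function $h$ satisfies
\begin{equation}\label{sector}
h(z)-h(0)\ge c|z|\ \text{ on }S_{ab},\qquad h(z)\le h(0)\ \text{ on }-S_{ab},
\end{equation}
with some $c>0$. This is possible for the following reason. Let $\xi$ now be a M\"obius map onto the upper half plane with $\xi(b)=0$ and $\xi(a)=\infty$. Take the arcs $|\xi|<\theta$ and $|\xi|>1/\theta$. Then $d\zeta/d\xi$ is a positive multiple of $((\xi^2-\theta^2)(1-\theta^2\xi^2))^{-1/2}$. So, as $\theta\to0$, a positive multiple of $h-h(0)$ converges in $C^1$, away from $a$ and $b$, to
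$$
\log\frac{|z-b|}{|z-a|}=\frac12\log\Big(1+\frac{2\re(z\,\overline{(a-b)})}{|z-a|^2}\Big).
$$
This gives \eqref{sector} away from $a$ and $b$. Near these points it follows from the maximum principle for the mixed boundary problem solved by $h$.

By Proposition \ref{half} and \eqref{sector}, there is a matrix function $v_{ab}$ on $S_{ab}$ such that
\begin{equation}\label{vab}
\mathcal K\phi(0)=\int v_{ab}\phi\,dx\ \text{ if }\supp\phi\subset S_{ab},\qquad\|v_{ab}\|_{L^{s'}(S_{ab}\setminus\DD_\rho)}\le C\rho^{-2/p}.
\end{equation}
Let $\psi\in W^{1,r}(\Omega)$ be supported in $S_{ab}$, with $L_2\psi\in L^s$ and with boundary values $f_0\in C_0^\infty(\gamma_+)$. Then $G_2L_2\psi=\psi-u_2^{f_0}$, and $\psi=0$ near $\gamma_-$. By \eqref{disj}, $\mathcal KL_2\psi=-u_1^{f_0}$, that is,
\begin{equation}\label{rep}
\int v_{ab}\,L_2\psi\,dx=-u_1^{f_0}(0).
\end{equation}

We claim that the functions $v_{ab}$ agree on overlaps. There are three cases.

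(1) \emph{The same $a$.} By \eqref{rep}, each row $v$ of $v_{ab_1}-v_{ab_2}$, extended by zero across a short arc around $a$, solves $L_2^\top v=0$. Since $v\in L^{s'}_{\rm loc}$, we have $\Delta v\in W^{-1,r'}_{\rm loc}$, so $v\in W^{1,r'}_{\rm loc}$. By Proposition \ref{ucp}, $v=0$ on the convex set $S_{ab_1}\cap S_{ab_2}$.

(2) \emph{The same $b$.} Let $\supp\phi\subset S_{ab}\cap S_{\tilde ab}$. By \eqref{sector}, both functions $\mathcal K\phi$ solve $L_1u=0$ near the radius $[0,b]$. They have the same Cauchy data near $b$, so they agree at $0$.

(3) \emph{The remaining case.} We have $(a-b_1)+(\tilde a-b_2)=(a-b_2)+(\tilde a-b_1)$. So each point of $S_{ab_1}\cap S_{\tilde ab_2}$ lies in $S_{ab_2}$ or in $S_{\tilde ab_1}$, and (1) and (2) apply.

Thus the $v_{ab}$ define one function $v$, with $\|v\|_{L^{s'}(\Omega\setminus\DD_\rho)}\le C\rho^{-2/p}$. Let $\eta_\rho$ be as in Section 5, with $|\nabla^2\eta_\rho|\le C/\rho^2$. The relatively open sets $S_{ab}\setminus(\supp f\setminus\gamma_+)$, with $\gamma_+$ the arc chosen for the pair $(a,b)$, cover $\overline\Omega\setminus\{0\}$. Split $\eta_\rho u_2^f$ by a finite partition of unity subordinate to them and apply \eqref{rep} to each piece. This gives
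$$
u_1^f(0)=-\int v\,L_2(\eta_\rho u_2^f)\,dx.
$$
Near $0$ write $u_2^f=\bu\tilde u$ with a frame $\bu$. Then $\nabla\tilde u\in L^p$ by Proposition \ref{car}(b), and $|\tilde u|\le C|z|^{1-2/p}$ because $\tilde u(0)=0$. H\"older's inequality gives $\|L_2(\eta_\rho u_2^f)\|_s\le C\rho^{2/r-2/p}$. Hence $|u_1^f(0)|\le C\rho^{2/r-4/p}=C\rho^{1/r}$, and we let $\rho\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Suppose that $F\in W^{-1,r'}$ is supported in a closed disc or a point $R\subset\Omega$, and that $F$ annihilates all $u_j^f$, $f\in C_0^\infty(\Gamma_+)$. Then
\begin{equation}\label{runge}
\supp G_j^\top F\subset R.
\end{equation}
Indeed, if $\psi$ is smooth, vanishes near $R$ and has boundary values $f$, then $\langle G_j^\top F,L_j\psi\rangle=\langle F,\psi-u_j^f\rangle=0$. So $G_j^\top F$ extends by zero across $\Gamma_+$ as a solution, and Proposition \ref{ucp} applies.

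Taking $F=c\delta_x$, we see that the vectors $u_j^f(x)$ span $\C^N$ for $j=1,2$. By Proposition \ref{point}, $u_1^f=gu_2^f$ for a unique invertible complex matrix $g(x)$. Locally $g=\bu_1\bu_2^{-1}$, where $\bu_j$ are frames whose columns are corresponding solutions $u_j^f$. So $g\in W^{1,r}_{\rm loc}(\Omega)$. Choosing the boundary values equal to the basis vectors near a point of $\Gamma_+$, we see that $g\to I$ at that point.

On a small disc write $\bu_j^{-1}L_j\bu_j=4D_j\partial$. Since $\bu_1^{-1}u_1^f=\bu_2^{-1}u_2^f$, we have $(M_1-M_2)\partial(\bu_2^{-1}u_2^f)=0$. So with $\mu$ as in \eqref{mu}, the functional $F(u)=\langle\mu,\partial(\bu_2^{-1}u)\rangle$ annihilates all $u_2^f$. By \eqref{runge}, $v=4\bu_2^\top G_2^\top F$ is supported in $R$. It satisfies the hypothesis of (P2) with $D=D_2$, and we can take $\tilde v=0$ outside $R$. Proposition \ref{ident} gives $M_1=M_2$. Therefore $L_1g=gL_2$.
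\end{proof}

\subsection*{Sets that do not interlace}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
It suffices to treat $N=1$ and then multiply the coefficients by the identity matrix. Fix $b\in\Gamma_-$ and let $\gamma_+$ be the smallest arc in $\partial\Omega\setminus\{b\}$ that contains $\Gamma_+$. It is open and contains no point of $\Gamma_-$. Hence $\Gamma_-\subset\gamma_-:=\partial\Omega\setminus\overline{\gamma_+}$. Let $\xi$ map $\Omega$ conformally onto the upper half plane, taking $\gamma_+$ to $(0,\infty)$. Put
$$
\theta=\im\xi,\qquad\omega=\varepsilon\im\exp(-\xi^{1/4}-\xi^{-1/4}).
$$
Both functions are harmonic, and $\theta=0$ on $\gamma_+\cup\gamma_-$. The function $\omega\in C^\infty(\overline\Omega)$ vanishes on $\gamma_+$ and is flat at the two endpoints of this arc.

For harmonic $u$ the equations
$$
\partial W_u=\theta\partial u-u\partial\theta,\qquad\db W_u=-\theta\db u+u\db\theta
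$$
are compatible and define $W_u$ up to a constant. We choose $W_\omega=O(\varepsilon)$ in $C^\infty(\overline\Omega)$ and put $Z=1+W_\omega$.

Now let $u=u_1^f$ with $f\in C_0^\infty(\gamma_+)$. Then $\nabla W_u=0$ on $\gamma_-$, and we normalize $W_u=0$ there. Define
$$
c=W_u/Z,\qquad\tilde u=u-\omega c.
$$
The derivatives of $c$ have at most power growth at the pole of $\xi$, so $\tilde u\in C^\infty(\overline\Omega)$. Moreover $\tilde u=u$ on $\partial\Omega$ and $\nabla\tilde u=\nabla u$ on $\gamma_-$. Differentiating $Zc=W_u$, we find
\begin{align*}
(Z-\theta\omega)\,\partial c&=\theta\partial\tilde u-\tilde u\partial\theta,\qquad
(Z+\theta\omega)\,\db c=-\theta\db\tilde u+\tilde u\db\theta,\\
Z\,\partial\db c&=\db\theta\,(\partial\tilde u+\omega\partial c)-\partial\theta\,(\db\tilde u+\omega\db c)-\partial Z\,\db c-\db Z\,\partial c,\\
\partial\db\tilde u&=-\partial\omega\,\db c-\db\omega\,\partial c-\omega\,\partial\db c.
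\end{align*}
For small $\varepsilon$, substitute the first two lines into the last. We obtain an equation $L_2\tilde u=0$ of the form \eqref{sys}, with coefficients independent of $f$. Each term in these coefficients contains a factor $\omega$ or $\nabla\omega$. So they belong to $C^\infty(\overline\Omega)$ and are $O(\varepsilon)$ there. In particular zero is not an eigenvalue, $\tilde u=u_2^f$, and \eqref{disj} holds.

The same formulas give $A_2=2\db(\theta\omega)+O(\varepsilon^2)$ and $B_2=-2\partial(\theta\omega)+O(\varepsilon^2)$. Hence
$$
\partial A_2-\db B_2=2\nabla\theta\cdot\nabla\omega+O(\varepsilon^2).
$$
The product $\nabla\theta\cdot\nabla\omega$ is not identically zero, since $\omega\not\equiv0$ and $\omega\to0$ as $\im\xi\to\infty$. On the other hand, gauge equivalence to $\Delta$ would give $2\db g=gA_2$ and $2\partial g=gB_2$. For scalar $A_2,B_2$ this forces $\partial A_2=\db B_2$.
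\end{proof}

\begin{remark}
Suppose that $\Gamma_+$ and $\Gamma_-$ do not interlace and have disjoint closures. Then uniqueness fails even for real scalar potentials, by the isospectral mechanism of \cite{DKN}. Enclose the sets in arcs $\gamma_\pm$ with disjoint closures, and let $\zeta=h+ih^*$ be the map onto a rectangle used above. Take a nonpositive $q\in C_0^\infty(0,\ell)$ that is not symmetric about $\ell/2$, and put
$$
A_j=B_j=0,\qquad Q_1=q(h)|\nabla h|^2,\qquad Q_2=q(\ell-h)|\nabla h|^2.
$$
These are distinct potentials in $C^\infty(\overline\Omega)$. For $Q_1$, the datum $\sin(kh^*)$ on $\gamma_+$ produces $\partial_hu=\sin(kh^*)/y_k(\ell)$ on $\gamma_-$, where $y_k''=(k^2-q)y_k$, $y_k(0)=0$ and $y_k'(0)=1$. Up to sign, $y_k(\ell)$ is the Wronskian of the solutions normalized in this way at the two ends. So it is unchanged when $q$ is reflected, and \eqref{disj} holds.
\end{remark}

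\end{document}
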